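# Generic rigidity in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Whiteley's conjecture that the generic three-dimensional rigidity matroid equals the $C_2^1$-cofactor matroid. Together with the work of Clinch, Jackson and Tanigawa, this gives a combinatorial characterisation of the generically rigid graphs in $\mathbb R^3$, and it proves conjectures of Dress, Graver and Tay–Whiteley. We deduce that generic rigidity in $\mathbb R^3$ can be decided in deterministic polynomial time.

## 1. Introduction

Generic rigidity in the plane was characterised by Pollaczek-Geiringer and Laman, and Lovász and Yemini explained the answer by Dilworth truncation. Antolini, Dewar and Tanigawa [1] showed that this method handles every Hadamard product of two linear spaces, plane rigidity being the motivating case, and that its natural extension to three factors fails. We address the problem behind this line of work, which goes back to Maxwell: characterise generic rigidity in space.

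Let $\mathcal R$ be the generic rigidity matroid of $K_n$ in $\mathbb R^3$, with rank function $r$. A graph on $n\ge3$ vertices is generically rigid exactly when its rank is $3n-6$. Let $\mathcal C$ be the generic $C_2^1$-cofactor matroid. Its matrix is obtained from the rigidity matrix by replacing each edge vector with $(a^2,ab,b^2)$, where $(a,b)$ is the edge vector of a generic plane placement. Whiteley [12, Conjecture 10.3.2] conjectured that $\mathcal R=\mathcal C$.

**Previous results.** Counting characterisations for $\mathcal R$ were known for special classes, including triangulated surfaces, $K_5$-minor-free graphs and squares of graphs; see [5]. A criterion of a different kind, by straightening Young tableaux, appears in [13]. Clinch, Jackson and Tanigawa proved that $\mathcal C$ is the maximal abstract 3-rigidity matroid [4] and determined its rank function [5]. For $\mathcal R$, their results give only an upper bound, and they left open a polynomial algorithm even for $\mathcal C$. In 2026, Jackson, Jordán and Villányi [8] showed that Whiteley's conjecture is equivalent to the Dress conjecture. Its special case, the X-replacement conjecture, was also open [7].

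**Theorem A.** $\mathcal R=\mathcal C$ for every $n$.

Consequently the results of [4, 5] hold for rigidity in $\mathbb R^3$. In particular,
$$r(G)=\min\big\{\,|G\cup C_1\cup\dots\cup C_t|-t\,\big\},$$
where $t\ge0$ and $C_1,\dots,C_t$ are edge sets of copies of $K_5$ in $K_n$, none contained in the union of its predecessors. The Dress conjecture, which is formula (1) below for $\mathcal R$, follows. So do Graver's maximality conjecture in dimension three and the Tay–Whiteley conjectures on X-replacement and double V-replacement.

**Theorem B.** The rank of a graph in $\mathcal R$ can be computed in deterministic polynomial time.

### Results used

Besides the classical fact that 0- and 1-extensions preserve independence in $\mathcal R$ [12], the proof of Theorem A uses three published results.

**(I) Maximality** [4]. For $n\ge5$, consider the matroids on $E(K_n)$ of rank $3n-6$ in which every $K_5$ is a circuit. By [10], these are the abstract 3-rigidity matroids. They include $\mathcal R$ and $\mathcal C$, and a set independent in any of them is independent in $\mathcal C$.

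**(II) Closed graphs** [5, Theorem 6.3]. Let $F$ be closed in $\mathcal C$, and let $\mathcal Y$ be its family of maximal cliques of size at least five. Let $m_e$ count the members of $\mathcal Y$ containing the edge $e$. Then
$$r_{\mathcal C}(F)=\sum_{Y\in\mathcal Y}(3|Y|-6)-\sum_{e\in F}(m_e-1).\tag{1}$$

**(III) The picture theorem** [11]. Let $p_v\in\mathbb C^4$ be generic. Consider a set of equations $h_v=a_i(p_v)$ in unknown scalars $h_v$ and unknown linear forms $a_i$. It is linearly independent if and only if every nonempty subset, involving $n'$ scalars and $m'$ forms, has at most $n'+4m'-4$ equations. This is where Dilworth truncation enters our proof.

### Outline

Sections 3–5 show that, wherever $\mathcal R=\mathcal C$ is already known, a certain coincidence between two independent motions must come from a common rigid body (Proposition 7). Section 6 applies this to a minimal counterexample. After a vertex of degree five is deleted, its neighbours must move affinely, so the motions are described by quadrics through five points. Counting quadrics forces these neighbours to have large degree, which contradicts the edge count.

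The analysis of motions at degree-five vertices follows the strategy of [4], and hinge counts like Lemma 3 occur in [5]. Differentiating stresses is familiar from global rigidity [6]. The role of quadrics goes back to Bolker and Roth [3].

## 2. Notation

Give each vertex $v$ a vector $p_v\in\mathbb C^4$, with all coordinates algebraically independent over $\mathbb Q$. We also view $p_v$ as a point of $\mathbb P^3$, and write $[abcd]=\det(p_a,p_b,p_c,p_d)$. "General" means in a dense Zariski-open set.

A *velocity* $u$ assigns to each vertex a linear form $u_v$ with $u_v(p_v)=0$. The *strain* of a pair is
$$e_{vw}(u)=u_v(p_w)+u_w(p_v).$$
These functionals represent $\mathcal R$. Indeed, rescale so that $p_v=(1,x_v)$ and write $u_v=(-\dot x_v\cdot x_v,\dot x_v)$. Then $e_{vw}=-(x_v-x_w)\cdot(\dot x_v-\dot x_w)$.

A *motion* of a graph $H$ is a velocity with zero strain on its edges. It is *trivial* if $u_v=s(p_v,\cdot)$ for a skew form $s$. Let $M(H)$ be the space of motions modulo trivial ones; it has dimension $3|V(H)|-6-r(H)$. The closure $\operatorname{cl}H$ consists of the pairs whose strain vanishes on $M(H)$. A motion is trivial on each clique of $\operatorname{cl}H$, and a trivial motion vanishing at three vertices is zero.

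For a vertex set $Y$, let $D(Y)$ be the space of vectors $\delta$ supported on $Y$ with $\sum\delta_vp_v=0$. It has dimension $\max(|Y|-4,0)$. A function on $Y$ is *linear* if it is a linear function of $p_v$, or equivalently if $D(Y)$ annihilates it.

A *stress* of $H$ is a symmetric matrix $\Omega$, supported on the edges and the diagonal, with $\sum_w\Omega_{vw}p_w=0$ for every $v$. The space $\Sigma(H)$ of stresses is naturally the space of linear relations among the strains of the edges of $H$.

We use the following elementary facts.

- **(F1)** $\Sigma(K_Y)=\operatorname{Sym}^2D(Y)$. For $z\in Y$, every element of $D(Y)$ is row $z$ of some stress of $K_Y$.
- **(F2)** $D(Y)+D(Y')=D(Y\cup Y')$ if $|Y\cap Y'|\ge4$.
- **(F3)** If the spaces $D(Y)$ are independent and $\Omega_Y\in\Sigma(K_Y)$, then $\sum\Omega_Y$ has rank $\sum\operatorname{rank}\Omega_Y$ and kernel $\bigcap\ker\Omega_Y$.

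## 3. Cluster families

A *family* $\mathcal Y$ is a finite indexed collection of vertex sets, each of size at least five. Put
$$U(\mathcal Y)=\bigcup_{Y\in\mathcal Y}K_Y,\qquad \Delta(\mathcal Y)=\sum_{Y\in\mathcal Y}D(Y),\qquad \mathcal Y(v)=\{Y\in\mathcal Y:v\in Y\}.$$
Call a nonempty family *solid* if $\Delta(\mathcal Y)=D(\bigcup\mathcal Y)$. This says that a function linear on every member is linear on the union.

**Lemma 1.**

(a) Every family can be partitioned into solid subfamilies whose spaces $\Delta$ are independent.

(b) If $\mathcal Y$ is solid, then $U(\mathcal Y)$ is rigid.

(c) Every family satisfies
$$2\dim\Sigma(U(\mathcal Y))\ \ge\ \sum_v\dim\Delta(\mathcal Y(v))-3\dim\Delta(\mathcal Y).$$

*Proof.* (a) Take a partition into as few solid subfamilies as possible, with unions $W_i$. If the $D(W_i)$ are dependent, so are the equations $h_v=a_i(p_v)$ for $v\in W_i$. A minimal dependent subset involves $m'\ge2$ forms, and by (III) it has rank at least $n'+4m'-4$. Its only solutions are therefore those in which all its forms are equal. The corresponding $m'$ subfamilies together form a solid family, a contradiction.

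(b) A motion is trivial on each member, hence linear on the union, hence trivial.

(c) For a solid family with union $W$, the bound $r\le3|W|-6$ gives
$$2\dim\Sigma\ \ge\ \sum_{v\in W}(\deg v-3)-3(|W|-4).$$
Also $\dim\Delta(\mathcal Y(v))\le\deg v-3$, since this space is supported on $v$ and its neighbours. In general, sum over the parts in (a) and use (F3). ∎

A *cluster family* is a family such that:

1. distinct members share at most two vertices;
2. the spaces $D(Y)$ are independent;
3. $\Sigma(U(\mathcal Y))=\sum_Y\Sigma(K_Y)$.

It is *loose* if no subfamily with at least two members has a rigid graph $U$.

**Lemma 2.** Let $\mathcal Y$ be a cluster family.

(a) Each $\mathcal Y(v)$ is a cluster family.

(b) If $\mathcal Y$ is loose and $0\ne\delta\in\Delta(\mathcal Y)$ is supported on a five-element set $X$, then $X$ lies in a member.

*Proof.* (a) The stress of a $K_5$ has rank one. By (F3), every $K_5$ in $U(\mathcal Y)$ therefore lies in a member.

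Write a stress of $U(\mathcal Y(v))$ as $\sum_{Y\in\mathcal Y}\Omega_Y$. By (F3), each $\Omega_Y$ is supported on $v$ and its neighbours. If $\Omega_Y\neq0$ and $v\notin Y$, then $v$ and four vertices of $Y$ form a $K_5$. The member containing it violates condition 1.

(b) Apply Lemma 1(a) to $\mathcal Y$ with $X$ adjoined. By independence, $\delta$ lies in the span of the $D(Y)$ for the other members in the part containing $X$. These members therefore form a solid family whose union contains $X$. By Lemma 1(b) and looseness, there is only one of them. ∎

For a vertex $v$ of $U(\mathcal Y)$, let $c_v=|\mathcal Y(v)|$. Let $m_e$ count the members containing an edge $e$ of $U(\mathcal Y)$, and put
$$\pi_v=\sum_{e\ni v}(m_e-1),\qquad \kappa_v=3(c_v-1)-\tfrac12\pi_v.$$

**Lemma 3.** A cluster family with $m\ge1$ members satisfies
$$\sum_v\kappa_v\le6(m-1),\qquad \kappa_v\ge\tfrac94(c_v-1).$$
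If $c_v=2$, then $\kappa_v\ge\frac52$. If the family is loose and $c_v=3$, then $\kappa_v\ge5$.

*Proof.* The stress space has dimension $\sum\binom{|Y|-3}2$, so
$$r(U)=\sum_Y(3|Y|-6)-\tfrac12\sum_v\pi_v=3|V(U)|+\sum_v\kappa_v-6m.$$
This gives the first inequality, with equality exactly when $U$ is rigid.

Apply it to $\mathcal Y(v)$. In that subfamily, $v$ contributes $\kappa_v$ and each neighbour $x$ contributes $\frac52(m_{vx}-1)$. Hence $2\pi_v\le3(c_v-1)$, with strict inequality if the family is loose and $c_v\ge2$. The remaining claims follow because $\pi_v$ is an integer. ∎

## 4. Two cluster families

Let $\mathcal Y_1,\mathcal Y_2$ be loose cluster families. Let $\mathcal Y$ be their disjoint union as indexed families, and let $U=U(\mathcal Y)$. Call the pair *compatible* if
$$\Sigma(U)=\sum_{Y\in\mathcal Y}\Sigma(K_Y).$$
An *overlap* is a set $B=Y_1\cap Y_2$ with $Y_i\in\mathcal Y_i$ and $|B|\ge5$. It lies in exactly one member of each family.

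Write $\Delta_i=\Delta(\mathcal Y_i)$, $\Delta_i(v)=\Delta(\mathcal Y_i(v))$ and $\Delta_0=\sum_BD(B)$. The last sum is direct, by applying independence first in $\mathcal Y_1$ and then in $\mathcal Y_2$. Each $\eta\in\Delta_1\cap\Delta_2$ has unique decompositions
$$\eta=\sum_{Y\in\mathcal Y_1}\eta_Y=\sum_{Y\in\mathcal Y_2}\eta_Y,\qquad\eta_Y\in D(Y).$$

**Proposition 4.** A compatible pair satisfies $\Delta_1\cap\Delta_2=\Delta_0$.

*Proof.* We use induction on $\sum|Y|$, and may assume that both families are nonempty.

**Step 1: every $K_5$ in $U$ lies in a member.** Write its stress as $\delta\delta^{T}=\Omega^1+\Omega^2$, where $\Omega^i\in\operatorname{Sym}^2\Delta_i$. If $\delta$ lies in neither $\Delta_i$, choose $f_i$ annihilating $\Delta_i$ but not $\delta$. Multiplying by $f_1^T$ on the left and $f_2$ on the right gives a contradiction. Now apply Lemma 2(b).

**Step 2: choosing a vertex to remove.** In each family $\sum_vc_v\ge5m$, so Lemma 3 gives $\sum_v(\kappa_v-\frac65c_v)<0$. The summand is $-\frac65$ when $c_v=1$, positive when $c_v=2$, and at least $\frac75$ when $c_v\ge3$. Adding the inequalities for the two families, we find a vertex $z$ that lies in exactly one member of one family and at most two members of the other.

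For a member $Y\ni z$, let $R(Y)$ consist of $z$ and the vertices of $Y$ that lie in another member of $\mathcal Y(z)$. We claim that some $Y\ni z$ satisfies
$$|R(Y)|\le4,\quad\text{or}\quad R(Y)\subseteq Y'\text{ for a member }Y'\text{ of the other family.}\tag{2}$$
This is clear unless $z$ lies in members $Y_a,Y_b$ of one family and a member $Y'$ of the other.

Suppose (2) fails for both $Y_a$ and $Y_b$. Then $Y_a\cap Y_b=\{z,h\}$ with $h\notin Y'$, and both sets meet $Y'$ in at least four vertices. Choose two vertices other than $z$ from each of these intersections. Together with $h$ they form a $K_5$. A member containing it would have to equal $Y'$, or to equal both $Y_a$ and $Y_b$. This contradicts Step 1.

**Step 3: the induction.** Fix $Y$ satisfying (2). Delete $z$ from $Y$, and discard $Y$ if only four vertices remain. The result is again a compatible pair; only the conditions on stresses need checking.

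Decompose a stress of the new union using the old members. Row $z$ of $\Omega_Y$ is supported on $R(Y)$. It is therefore zero or lies in $D(Y\cap Y')$. In the second case, (F1) lets us make it zero by transferring a stress of $K_{Y\cap Y'}$ from $\Omega_Y$ to $\Omega_{Y'}$. For a stress of the modified family alone, this row is supported on at most two vertices, so it is zero.

By induction, every $\eta\in\Delta_1\cap\Delta_2$ with $\eta_Y(z)=0$ lies in $\Delta_0$. Suppose the proposition fails. Then $\Delta_0$ has codimension one in $\Delta_1\cap\Delta_2$, and every $\eta$ outside $\Delta_0$ has $\eta_Y\ne0$.

**Step 4: three marked vertices.** Call $v$ *marked* if $\Delta_1(v)\cap\Delta_2(v)\not\subseteq\Delta_0$. All marked vertices lie in $Y$; let $\mu$ be their number. Note that
$$\Delta_0\cap\Delta_1(v)\cap\Delta_2(v)=\bigoplus_{B\ni v}D(B).$$
Write $\sum^{\pm}_S$ for the sum over members minus the sum over overlaps. Then
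$$\dim\Sigma(U)\le{\sum_S}^{\pm}\binom{|S|-3}2,\qquad \dim\Delta(\mathcal Y)={\sum_S}^{\pm}(|S|-4)-1,$$
$$\sum_v\dim\Delta(\mathcal Y(v))={\sum_S}^{\pm}|S|(|S|-4)-\mu.$$
Lemma 1(c) now gives $\mu\ge3$. Let $A$ consist of three marked vertices. They are pairwise adjacent in $U$.

**Step 5: the contradiction.** For an overlap $B=Y_1\cap Y_2$, the set $A$ cannot meet both $Y_1\setminus B$ and $Y_2\setminus B$. Otherwise two vertices of $A$ and three of $B$ would form a $K_5$ lying in no member. Choose $Y_B\in\{Y_1,Y_2\}$ with $A\cap Y_B=A\cap B$.

Choose a projection $\rho_B:D(Y_B)\to D(B)$ that kills $D(B')$ for every other overlap $B'\subseteq Y_B$. The map
$$\eta\longmapsto\eta-\sum_B\rho_B(\eta_{Y_B})$$
on $\Delta_1\cap\Delta_2$ kills $\Delta_0$ and is the identity modulo $\Delta_0$. Its image is thus spanned by one vector $\eta^*\notin\Delta_0$.

By the choice of $Y_B$, this map preserves $\Delta_1(a)\cap\Delta_2(a)$ for each $a\in A$. Since each $a$ is marked, $\eta^*$ lies in all three of these spaces. Its nonzero components therefore belong to members containing $A$, and each family has at most one such member. Hence $\eta^*\in D(Y_1)\cap D(Y_2)\subseteq\Delta_0$ for some $Y_1,Y_2$, a contradiction. ∎

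**Enlargement.** Suppose members $Y_1,Y_2$ of different families share three or four vertices. Add a new generic vertex $b$ to both. Each family remains a loose cluster family, by (F1). Compatibility persists because row $b$ of any stress lies in $D(Y_1+b)+D(Y_2+b)$, by (F2), and can be removed using (F1).

By repeating this, we can arrange that any two members share at most two or at least five vertices. Call such a pair *enlarged*.

In an enlarged pair, join two members when they intersect in an overlap. Call the connected components *classes*, and let $Z_T$ be the union of the class $T$.

**Lemma 5.** In an enlarged compatible pair:

(a) an edge lying in two members of a class lies in members of both families;

(b) the sets $Z_T$ form a cluster family.

*Proof.* Order a class so that each member $Y$ after the first overlaps an earlier member $Y^*$. By (F2), every initial segment is solid. Let $Z$ be the union of the members before $Y$. We claim that
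$$Y\cap Z=Y\cap Y^*.\tag{3}$$
Say $Y\in\mathcal Y_1$, and suppose $x\in(Y\cap Z)\setminus Y^*$. Let $\delta$ be the dependency on $x$ and four vertices of $Y\cap Y^*$. Since $\delta\in D(Z)$, we can write $\delta=\delta_1+\delta_2$, with $\delta_i$ coming from earlier members of $\mathcal Y_i$.

Proposition 4 gives $\delta-\delta_1\in\Delta_0$. Its $Y$-component is $\delta$, so $\delta\in\Delta_0\subseteq\Delta_2$. By Lemma 2(b), the support of $\delta$ lies in a member of $\mathcal Y_2$, which must be $Y^*$. This contradiction proves (3).

Equation (3) gives (a). It also shows, by induction along the order, that every clique of $U(T)$ lies in a member of $T$.

By Proposition 4, all relations among the spaces $D(Y)$ come from overlaps, so the spaces $D(Z_T)$ are independent. Each $U(T)$ is rigid. Hence a stress of $\bigcup K_{Z_T}$ can be reduced to a stress of $U$ by subtracting stresses of the graphs $K_{Z_T}$. This proves conditions 2 and 3.

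For condition 1, let $e$ be a pair in $Z_T\cap Z_{T'}$, where $T\ne T'$. Suppose $e\notin U(T)$. Choose a stress $\Omega$ of $U(T)+e$ with coefficient one on $e$. Choose $\Omega'$ likewise for $T'$, or put $\Omega'=0$ if $e\in U(T')$. Then $\Omega-\Omega'\in\Sigma(U)$. Compatibility and (F3) give $\Omega\in\sum_{Y\in T}\Sigma(K_Y)$, which is impossible.

Thus $Z_T\cap Z_{T'}$ is a clique of both $U(T)$ and $U(T')$, so it lies in a member of each class. These members share at most two vertices. ∎

## 5. Equal strain ratios

Throughout this section, assume that $\mathcal R=\mathcal C$ on the vertex set of $H$.

Let $F$ be a closed graph on that set, and let $\mathcal Y_F$ be its family of maximal cliques of size at least five. Then
$$\mathcal Y_F\text{ is a loose cluster family, and }\ \Sigma(F)=\bigoplus_{Y\in\mathcal Y_F}\Sigma(K_Y).\tag{4}$$
Indeed, maximality excludes rigid unions of two or more members. This gives condition 1 and looseness, and Lemma 1 then gives condition 2. Finally, (1) says that $\dim\Sigma(F)=\sum\binom{|Y|-3}2$.

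**Lemma 6.** Suppose $e_{jy'}=\tau e_{jy}\ne0$ on $M(H)$, so that $\tau$ is a rational function of the coordinates. There is a stress $\Omega$ of $H+jy+jy'$, with $\Omega_{jy}=-\tau$ and $\Omega_{jy'}=1$, such that
$$\nabla\tau=\Omega u$$
for every motion $u$ of $H$ with $e_{jy}(u)=1$. Here $(\nabla\tau)_x=\partial\tau/\partial p_x$.

*Proof.* Choose such a stress with entries rational in the coordinates. Differentiate $\Omega p=0$ and pair the result with $u$. This gives
$$\sum_{vw}\dot\Omega_{vw}e_{vw}(u)+\sum_x(\Omega u)_x(\dot p_x)=0.$$
The first sum, taken over edges, equals $-\dot\tau$. ∎

**Proposition 7.** Let $j,k,y,y'$ be distinct vertices. Suppose that on $M(H)$ the strains $e_{jy},e_{ky}$ are linearly independent and
$$e_{jy'}=\tau e_{jy},\qquad e_{ky'}=\tau e_{ky},\qquad\tau\ne0.$$
Let $P$ be the set of vertices on whose positions $\tau$ depends. Then $y,y'\in P$ and $|P|\ge5$. Moreover, $P$ is a clique of $\operatorname{cl}H$, and $P+j$ is a clique of $\operatorname{cl}(H+jy)$.

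*Proof.* Put $F_1=\operatorname{cl}(H+jy)$ and $F_2=\operatorname{cl}(H+ky)$. Their intersection is $\operatorname{cl}H$, and their union has rank $r(H)+2$. Counting dimensions gives $\Sigma(F_1\cup F_2)=\Sigma(F_1)+\Sigma(F_2)$. Thus the families $\mathcal Y_i=\mathcal Y_{F_i}$ form a compatible pair.

Choose a motion $u$ of $H$ with $e_{jy}(u)=e_{ky}(u)=1$. An edge of $F_1\cup F_2$ has zero strain under $u$ exactly when it lies in $\operatorname{cl}H$. Lemma 6 gives stresses with $\Omega^1u=\nabla\tau=\Omega^2u$. Write
$$\Omega^1=\sum_{Y\in\mathcal Y_1}\Omega_Y,\qquad-\Omega^2=\sum_{Y\in\mathcal Y_2}\Omega_Y.$$
Now enlarge the pair, extending $u$ and these stresses by zero. For each class put $\Omega_T=\sum_{Y\in T}\Omega_Y$. Since $\sum_T\Omega_Tu=0$, Lemma 5 and (F3) give $\Omega_Tu=0$ for every $T$.

Define the *work* of a stress $\Omega$ on an edge $vw$ to be $\Omega_{vw}e_{vw}(u)$. The total work of any stress is zero, and the works on the edges at $x$ sum to $(\Omega u)_x(p_x)$. So the work of $\Omega_T$ sums to zero at every vertex.

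Call $T$ *active* if $\Omega_T$ has nonzero work on some edge. The edges with nonzero work then form a graph of minimum degree at least two, and this graph is not a triangle. It therefore has at least four vertices, which we call the *work vertices* of $T$.

The work of $\sum_T\Omega_T=\Omega^1-\Omega^2$ is nonzero exactly on $jy,jy',ky,ky'$. Call these edges and their four endpoints *terminal*.

**Claim: there is exactly one active class.**

Start with the cluster family $\{Z_T\}$. Repeatedly delete an inactive member that shares at most four vertices with the union of the others. The result is still a cluster family: in a stress of the smaller union, the component on the deleted member is supported on at most four vertices, so it vanishes.

Let $m,c_v,\kappa_v$ refer to the final family. Put $\kappa'_v=\kappa_v+\frac32$ at terminals and $\kappa'_v=\kappa_v$ elsewhere. By Lemma 3, $\sum\kappa'_v\le6m$. Let each vertex give $\kappa'_v/c_v$ to each member containing it. Lemma 3 gives the following bounds.

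- A vertex with $c_v\ge2$ gives at least $\frac54$.
- A terminal gives at least $\frac32$, with equality only if $c_v=1$.
- A nonterminal work vertex gives at least $\frac32$. Indeed, two edges at it have nonzero work in the same class, and each must be cancelled by another class. These two other classes are distinct, by condition 1. Hence $c_v\ge3$.

An inactive member therefore receives at least $\frac{25}4$, and an active member at least $6$. Since the total is at most $6m$, every member is active and receives exactly $6$, and each terminal has $c_v=1$.

The terminal edges form a cycle, so they all lie in one member $Z_{T_0}$. This member receives $6$ from the terminals alone, so it is disjoint from the other members. If $m>1$, deleting it leaves a cluster family with $m-1$ members and $\sum\kappa_v=6(m-1)$, contrary to Lemma 3. This proves the claim.

By Lemma 5(a), an edge of $F_1\cup F_2$ with nonzero strain lies in at most one member of each class. Hence an individual $\Omega_Y$ can have nonzero work only if $Y\in T_0$, and only on terminal edges.

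Let $Y_1$ be the member with nonzero work on $jy$. It belongs to $\mathcal Y_1$, so it contains neither $ky$ nor $ky'$. Its total work is zero, so it also carries the work on $jy'$. Likewise, one member $Y_2\in\mathcal Y_2$ carries the work on $ky$ and $ky'$.

Every other $\Omega_Y$ has zero work on every edge, so it is a stress of $\operatorname{cl}H$. By (4), it is a sum of stresses of cliques on which $u$ is linear. Thus $\Omega_Yu=0$. Consequently
$$\nabla\tau=\Omega_{Y_1}u=-\Omega_{Y_2}u,$$
and $P\subseteq Y_1\cap Y_2$. This proves both clique assertions.

The work of $\Omega^1$ sums to $-\tau$ at $y$ and to $\tau$ at $y'$, so $y,y'\in P$. Each of the four coordinate vectors of $\nabla\tau$ lies in $D(P)$, so $|P|\ge5$. ∎

## 6. Proof of Theorem A

The theorem is clear for $n\le5$. Suppose it fails, and take the least such $n$. By (I), some base $G$ of $\mathcal C$ is dependent in $\mathcal R$. Thus $G$ has $3n-6$ edges and a nontrivial motion. Every subgraph of $G$ on fewer than $n$ vertices is independent in $\mathcal R$, and Section 5 applies to it.

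For every vertex $v$ and every set $S$ of its neighbours,
$$r\big((G-v)\cup K_S\big)\ge r(G-v)+|S|-3.\tag{5}$$
This holds in $\mathcal C$ because, once $K_S$ is present, three edges from $v$ to $S$ span all the others. It then holds in $\mathcal R$ by minimality.

The edge count gives minimum degree at least three. A vertex of degree three would make $G$ a 0-extension of an independent graph. By (5), a vertex of degree four would make it a 1-extension. So $G$ has minimum degree at least five.

We need one algebraic observation.

**(F4)** Let $\phi\ne0$ and $\psi$ be vector-valued forms of degrees one and two whose values are everywhere parallel. If the values of $\psi$ span at least two dimensions, then $\psi=\ell\phi$ for a scalar linear form $\ell$.

Indeed, this holds with $\ell$ rational. The form $\phi$ then has two independent, hence coprime, coordinates, so $\ell$ is a polynomial.

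### 6.1 Vertices of degree five

**Lemma 8.** Let $v$ have degree five and neighbour set $X$, and put $H=G-v$.

(a) Every motion of $H$ is linear on $X$. Thus $u_x=g(p_x,\cdot)$ on $X$ for a unique bilinear form $g$.

(b) The quadric $q(t)=g(t,t)$ vanishes at the points of $X$, and $u\mapsto q$ is injective on the two-dimensional space $M(H)$.

(c) These quadrics have no common linear factor.

*Proof.* Label $X=\{1,\dots,5\}$, and let $\delta$ span $D(X)$. By (5), the strains $e_{ij}$ span $M(H)^*$, and they do not all vanish on any four vertices of $X$.

Place $v$ at $\sum s_ip_i$. A motion of $H$ extends to $v$ exactly when it is killed by
$$\phi(s)=\sum_js_jf_j\quad\text{and}\quad\psi(s)=\sum_{i<j}s_is_je_{ij},\qquad\text{where }f_j(u)=\sum_i\delta_iu_i(p_j).\tag{6}$$
The first condition makes the five equations for $u_v$ consistent, and the second says that $u_v(p_v)=0$. Since $G$ is flexible for generic $p_v$, the forms $\phi$ and $\psi$ are everywhere parallel.

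Assertion (a) says that $\phi=0$. Suppose otherwise. By (F4), $\psi=\ell\phi$, so
$$e_{ij}=\ell_if_j+\ell_jf_i,\qquad\ell_if_i=0.$$
The $f_j$ span two dimensions and satisfy $\sum\delta_jf_j=0$, so at least three are nonzero. At least two $\ell_i$ are nonzero, since otherwise all strains vanish on four vertices. After relabelling, $\ell$ has support $\{1,2\}$, $f_1=f_2=0$, and $f_3,f_4,f_5$ are pairwise independent.

For $j=3,4,5$, we have $e_{1j}=\ell_1f_j$ and $e_{2j}=\ell_2f_j$. Apply Proposition 7 with $\tau=\ell_2/\ell_1$, and normalise all motions to vanish on $P$. Then $u_1=u_2=0$, and for $j=3,4,5$ the condition $f_j(u)=0$ implies $u_j=0$. Thus $u_j=f_j(u)\nu_j$ for fixed linear forms $\nu_j$.

From $e_{34}=e_{35}=0$ and pairwise independence, we get $\nu_4(p_3)=\nu_5(p_3)=0$. Then $f_3=\sum\delta_iu_i(p_3)=0$, a contradiction. This proves (a).

For (b), we have $q(p_x)=u_x(p_x)=0$. Injectivity holds because $q$ determines the strains $e_{ij}=g(p_i,p_j)+g(p_j,p_i)$.

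For (c), suppose $q=\ell f$, with $\ell$ fixed and $f$ ranging over a two-dimensional space of linear forms. Each point of $X$ lies on the plane $\ell=0$ or on the line where all the $f$ vanish. By genericity, we may assume that $3,4,5$ lie on the plane and $1,2$ on the line.

Then $e_{ij}=\ell(p_i)f(p_j)$ for $i\le2<j$. Proposition 7 applies with $\tau=[2345]/[1345]$. This depends on $p_1$ and $p_3$, so $e_{13}=0$, a contradiction. ∎

### 6.2 Their neighbours

**Lemma 9.** Every neighbour of a vertex of degree five has degree at least seven.

*Proof.* Keep the notation of Lemma 8, and suppose $w\in X$ has degree at most six. Put
$$J=X-w,\qquad N=N_H(w),\qquad M=M(H-w).$$
Then $|N|\in\{4,5\}$ and $\dim M=|N|-1$. The sets $N$ and $J$ may intersect. Since $H$ is independent,
$$\text{no four vertices of }N\text{ form a clique of }\operatorname{cl}(H-w).\tag{7}$$

For a motion $u$ of $H-w$, define $g$ by $u_j=g(p_j,\cdot)$ for $j\in J$. Put
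$$q(t)=g(t,t),\qquad\epsilon_y(t)=u_y(t)+g(t,p_y)\quad(y\in N).$$
These depend linearly on the class of $u$ in $M$. They satisfy
$$q(p_j)=0,\qquad\epsilon_y(p_j)=e_{jy},\qquad\epsilon_y(p_y)=q(p_y),$$
where $e_{jj}=0$. If $y\in J$, then $\epsilon_y$ is the derivative of $q$ at $p_y$. Define
$$L_t=\{u\in M:\ q(t)=0\text{ and }\epsilon_y(t)=0\text{ for all }y\in N\}.$$
By Lemma 8, restriction identifies $M(H)$ with $L_{p_w}$; the inverse sets $u_w=g(p_w,\cdot)$. Since $p_w$ is generic, for general $t$ the space $L_t$ has dimension two and $u\mapsto q$ is injective on it.

Let $M'$ be the span of the general $L_t$, and let $\mathcal Q$ be the space of quadrics arising from $M'$. A two-dimensional subspace of $\mathcal Q$ vanishes at a general point, so $\dim\mathcal Q\ge3$.

Let $A$ be the set of $y\in N$ for which $\epsilon_y$ vanishes identically on $M'$. All quadrics in $\mathcal Q$ pass through the points of $J\cup A$ and are singular at those of $J\cap A$. We claim that
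$$|A|\ge2\quad\Longrightarrow\quad A\cap J=\varnothing\ \text{ and }\ |A|\le3.\tag{8}$$
Indeed, the quadrics singular at one generic point and passing through four others form a space of dimension two. Those singular at two and passing through two others form a space of dimension one. Those through eight generic points form a space of dimension two. In each case there is no room for $\mathcal Q$.

**Case 1: $\dim M'=3$.** As functionals on $M'$, the values $\epsilon_y(t)$ and $q(t)$ are parallel, because they kill $L_t$. By (8), some $\epsilon_y$ is nonzero on $M'$. Then (F4) gives $q=\ell\epsilon_y$ with $\ell$ fixed, contradicting Lemma 8(c).

We may now assume that $|N|=5$ and that $M'=M$ has dimension four. Then
$$\text{no linear combination of the }\epsilon_y\text{ has rank one as a map }M\to(\mathbb C^4)^*,\tag{9}$$
since its kernel would contain the general $L_t$. Consider the linear space of maps
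$$E(t):M\to\mathbb C^N,\qquad u\mapsto(\epsilon_y(t))_{y\in N}.$$
Their general rank is one or two.

**Case 2: the general rank is one.** A linear space of maps of rank at most one has a common image line or a common kernel hyperplane. By (9), we therefore have $\epsilon_y=\alpha_yf$, with scalars $\alpha_y$ and a map $f:M\to(\mathbb C^4)^*$ of rank at least two.

Put $S=N\setminus A$. Choose $j,k\in J$ such that the functionals $f(p_j),f(p_k)$ are independent. Since $e_{jy}=\alpha_yf(p_j)$ and $e_{jj}=0$, we have $j\notin S$, and likewise $k\notin S$. Proposition 7, applied to each pair in $S$, shows that $S$ is a clique of $\operatorname{cl}(H-w)$. By (7) and (8), $|S|\in\{2,3\}$ and $A\cap J=\varnothing$.

Let $x=\sum_{y\in S}\lambda_yp_y$, where $\sum\lambda_y\alpha_y=0$. Since all strains within $S$ vanish,
$$0=\sum_y\lambda_y\epsilon_y(x)=q(x).$$
Thus $\mathcal Q$ vanishes on a hyperplane $\Lambda$ of the projective span of $S$, and $\Lambda$ contains no point of $S$.

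Suppose $|S|=3$. The quadrics through the six points $J\cup A$ form a four-dimensional space. Its only base points are those six points, as one sees from pairs of planes. This space contains $\mathcal Q$, so its restriction to the line $\Lambda$ has dimension at most one. It therefore has a base point on $\Lambda$. But none of the six points lies on $\Lambda$.

Suppose $S=\{y,y'\}$. Then $\mathcal Q$ is the whole space of quadrics through the seven generic points $J\cup A$. Its base locus is finite, as it already is for seven vertices of a cube. The point $\Lambda$ is a base point on the line $p_yp_{y'}$, different from $p_y$ and $p_{y'}$. If $y,y'\in J$, this line has three base points and so lies in the base locus, which is impossible. If, say, $y'\notin J$, then $p_{y'}$ is generic relative to $p_y$ and the base locus. It cannot then lie on a line joining $p_y$ to another base point.

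**Case 3: the general rank is two.** Now $L_t=\ker E(t)$. A family of two-dimensional subspaces that meet pairwise either lies in a three-dimensional space or has a common nonzero vector. The first alternative is excluded because $M'=M$. A common vector would have $q=0$, contrary to injectivity. Hence $L_t\cap L_{t'}=0$ for general $t,t'$.

At a point $t$ of maximum rank, differentiation gives $E(t')\ker E(t)\subseteq\operatorname{im}E(t)$. It follows that the image of $E(t)$ is constant. We can therefore write $\epsilon_y=\alpha_y\cdot\mathbf f$, where $\alpha_y\in\mathbb C^2$ and $\mathbf f=(f_1,f_2)$ consists of two of the $\epsilon_y$.

The quadratic coordinates of $f_1(t)\wedge f_2(t)\in\bigwedge^2M^*$ have no common factor. Otherwise the $L_t$ would be described by a linear space of decomposable bivectors and would meet pairwise. Since $q(t)$ kills $L_t$, Cramer's rule now gives
$$q(t)=\boldsymbol\ell(t)\cdot\mathbf f(t)$$
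for a fixed pair of linear forms $\boldsymbol\ell=(\ell_1,\ell_2)$. These forms are independent, by Lemma 8(c).

Subtracting a trivial motion, normalise $g(t,t')=\mathbf f(t)\cdot\boldsymbol\ell(t')$. Then
$$u_j=\mathbf f(p_j)\cdot\boldsymbol\ell\quad(j\in J),\qquad u_y=(\alpha_y-\boldsymbol\ell(p_y))\cdot\mathbf f\quad(y\in N).\tag{10}$$
The map $u\mapsto\mathbf f$ is injective, so its image has a four-dimensional annihilator $\mathcal A\subset\mathbb C^2\otimes\mathbb C^4$. Call a vertex $z$ *special* if $u\mapsto\mathbf f(p_z)$ has rank at most one. Equivalently, $\beta\otimes p_z\in\mathcal A$ for some $\beta\ne0$.

Any four special vertices supply a basis of $\mathcal A$. A fifth would force all their vectors $\beta$ to be parallel. This would give $\beta\cdot\mathbf f=0$, which is impossible. So there are at most four special vertices.

Let $N_0=\{y\in N:u_y=0\text{ for all }u\}$. By (7), $|N_0|\le3$. Every $y\in N\setminus N_0$ is special, by (10) and $u_y(p_y)=0$. Such a $y$ is not in $J$, since $u\mapsto u_y$ would then have rank one, contrary to (9).

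Also, every $j\in J$ with $\boldsymbol\ell(p_j)\neq0$ is special. There are at least two of these, since at most two generic points lie on the line $\boldsymbol\ell=0$.

There are thus exactly four special vertices, two in $N\setminus N_0$ and two in $J$. Label $J=\{1,2,3,4\}$ so that $1,2$ are not special; then $\boldsymbol\ell(p_1)=\boldsymbol\ell(p_2)=0$. The basis of $\mathcal A$ shows that no $\mathbf f(p_j)$ vanishes identically. Hence $N_0\cap J=\varnothing$.

Choose distinct $a,b\in N_0$. The form $u_3$ vanishes at $p_1,p_2,p_3$, so $u_3=h(u)[123\,\cdot\,]$ for a nonzero functional $h$. Therefore
$$e_{3b}=\tau e_{3a}\ne0,\qquad\tau=[123b]/[123a].$$
Put $F=\operatorname{cl}((H-w)+3a)$. By Lemma 6 and (4), the coordinate vectors of $\nabla\tau$ lie in $\Delta(\mathcal Y_F)$. They are supported on $\{1,2,3,a,b\}$ and are not all zero. By Lemma 2(b), this set is a clique of $F$.

A motion with $h(u)=0$ is a motion of $F$ that vanishes at $3,a,b$. It therefore vanishes at $1$. By (10), vertex $1$ is special, a contradiction. ∎

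### 6.3 Vertices of degree seven

**Lemma 10.** A vertex of degree seven has at most five neighbours of degree five.

*Proof.* Suppose $w$ has neighbours $v_1,\dots,v_6,y$, where each $v_i$ has degree five. By Lemma 9, the $v_i$ are pairwise nonadjacent. Let $X_i$ be the neighbour set of $v_i$, and let $\delta^i$ span $D(X_i)$. Put
$$J_i=X_i-w,\qquad H_0=G-\{v_1,\dots,v_6\}.$$
Then $\dim M(H_0)=12$ and $\dim M(H_0-w)=10$. For a motion of either graph, define $g_i$ by $u_x=g_i(p_x,\cdot)$ on $J_i$, and put $q_i(t)=g_i(t,t)$.

Let $\phi_i,\psi_i\in M(H_0)^*$ be the two conditions (6) for extending a motion to $v_i$. The ten functionals with index different from $i$ cut out $M(G-v_i)$, so they are independent. On that space, Lemma 8 gives $\phi_i=0$ and $\psi_i=q_i(p_{v_i})\ne0$.

The twelve functionals therefore satisfy exactly one relation, and it involves every $\phi_i$ and no $\psi_i$. The span $\Phi$ of the $\phi_i$ has dimension five and is spanned by any five of them. In particular, it does not depend on $p_{v_i}$.

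Since $\phi_i(u)=\sum_x\delta^i_xu_x(p_{v_i})$ and $p_{v_i}$ is generic, $\Phi$ contains $u\mapsto\sum_x\delta_x^iu_x(t)$ for every $t$. Thus the space $L\subseteq M(H_0)$ of motions linear on every $X_i$ is the annihilator of $\Phi$, and it has dimension seven.

The map $u\mapsto(q_1,\dots,q_6)$ is injective on $L$. Indeed, a motion in its kernel extends to $G-v_1$ and has $q_1=0$, so it is trivial by Lemma 8(b).

On $M(H_0-w)$, define
$$E(t)u=\Big(\big((g_i-g_1)(t,\cdot)\big)_{i=2}^6,\ \ u_y(t)+g_1(t,p_y)\Big).$$
Restriction identifies $L$ with $\{u\in\ker E(p_w):q_1(p_w)=0\}$. So, for general $t$, the kernel of $E(t)$ has dimension seven or eight, and $u\mapsto(q_i)$ is injective on it.

**Dimension seven.** In this case every $q_i(t)$ vanishes on $\ker E(t)$. The kernels at three general points have a common nonzero element $u$, since each has codimension three in a ten-dimensional space. By linearity of $E$, each quadric $q_i$ of $u$ vanishes on the plane through these points. It also vanishes at the four noncoplanar points of $J_i$, which lie off that plane. Hence every $q_i=0$, contradicting injectivity.

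**Dimension eight.** Put $Z=\bigcup J_i$. The kernels at four general points meet in dimension at least two. On their intersection, all the $g_i$ agree. Their common quadric passes through $Z$ and $y$, and is singular at $y$ if $y\in Z$. Injectivity gives $9-|Z|\ge2$ if $y\notin Z$, and $7-|Z|\ge2$ otherwise. Thus $|Z|\le7$.

Let $\rho$ be the dimension of the span of the $\delta^i$. Extend each $u\in\ker E(p_w)$ by $u_w=g_1(p_w,\cdot)$, without requiring $u_w(p_w)=0$. Its restriction to $Z+w$ determines all the $q_i$.

The assignments of linear forms to $Z+w$ that are linear on every $X_i$ form a space of dimension $4(|Z|+1-\rho)$. The conditions $u_z(p_z)=0$ for $z\in Z$ are independent on this space, since they are already independent on the globally linear assignments. Subtracting the trivial motions gives
$$8\le4(|Z|+1-\rho)-|Z|-6.$$
Hence $\rho\le2$. If $\rho=1$, then $|Z|=4$, which violates the inequality. So $\rho=2$.

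We may assume that $\delta^1,\delta^2$ span all the $\delta^i$. Then $Z=J_1\cup J_2$, and
$$m:=|J_1\cap J_2|=8-|Z|\in\{1,2,3\}.$$
Intersect the kernels at $4-m$ general points. The resulting space has dimension at least $2+2m$. On it, $(g_2-g_1)(t,\cdot)$ vanishes at those points and at the $m$ points of $J_1\cap J_2$, so $g_1=g_2$.

All the $g_i$ then agree, and their common quadric passes through $Z$. Injectivity gives $2+2m\le10-|Z|=2+m$, a contradiction. ∎

### 6.4 The final count

By Lemmas 9 and 10, the vertices of degree five are pairwise nonadjacent, and a vertex of degree $d\ge6$ has at most $5(d-6)$ neighbours of degree five. For $d\ge8$ this bound is automatic.

If $n_5$ is the number of vertices of degree five, it follows that
$$5n_5\le5\sum_{\deg z\ge6}(\deg z-6).$$
Hence $\sum_z(\deg z-6)\ge0$. But $G$ has $3n-6$ edges, so this sum equals $-12$. This contradiction proves Theorem A. ∎

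**Remark.** The analogous theorem is false in $\mathbb R^4$, where $K_{6,6}$ is dependent for rigidity but independent in the cofactor matroid. For that graph, the step that fails is (8). Ten generic points of $\mathbb P^4$ lie on five independent quadrics, whereas eight generic points of $\mathbb P^3$ lie on only two.

## 7. Proof of Theorem B

Take variables $x_v^a$, for vertices $v$ and $a\in\{1,2,3\}$. Let variables with different superscripts commute, and impose no other relations. We use two results about the resulting $\mathbb Q$-algebra.

- It has a universal skew field of fractions $\mathbb U$. A square matrix that becomes invertible under some scalar substitution is invertible over $\mathbb U$ (Klep, Vinnikov and Volčič [9]).
- For a fixed number of mutually commuting sets of noncommuting variables, the rank over $\mathbb U$ of a matrix of rational linear forms can be computed in deterministic polynomial time (Arvind, Chatterjee and Mukhopadhyay [2, Theorem 1]).

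Assume $n\ge5$. Form the usual rigidity matrix in these variables. The row of $vw$ has $x_v^a-x_w^a$ in column $(v,a)$, its negative in column $(w,a)$, and zeros elsewhere. Let $\mathcal N$ be its row matroid over $\mathbb U$. By scalar substitution, every set independent in $\mathcal R$ is independent in $\mathcal N$.

The three translations lie in the right kernel of this matrix. So do the three rotations, given by $u_v^a=x_v^b$ and $u_v^b=-x_v^a$ for $a<b$, with the third coordinate zero. This holds because
$$(x_v^a-x_w^a)(x_v^b-x_w^b)=(x_v^b-x_w^b)(x_v^a-x_w^a).$$
These six vectors are independent on any set of at least three vertices, again by scalar substitution.

Thus $\mathcal N$ has rank $3n-6$, and every $K_5$ is a circuit. By (I), every set independent in $\mathcal N$ is independent in $\mathcal C$. Theorem A now gives $\mathcal N=\mathcal R$, so the algorithm of [2] computes $r$. ∎

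A similar route from maximality to an algorithm was proposed for bipartite rigidity by Brakensiek, Chen, Dhar and Zhang; see [14].
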